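\documentclass[12pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}
\newcommand{\one}{\mathbf{1}}
\newcommand{\iu}{\boldsymbol{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ce}{\tilde{c}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Permutation-twisted vertex operators and the well-ordering of effective central charges}
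\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple self-dual vertex operator algebra of CFT type, and let $\chi(\beta)=\sum_n \dim V_{(n)}e^{-\beta n}$. By counting zeros and poles of two-point functions of permutation-twisted vertex operators, we prove that $\chi(k\beta)^k\leq\chi(\beta)$ for all positive integers $k$. Consequently, the effective central charge $\ce=\lim_{\beta\to0}6\pi^{-2}\beta\log\chi(\beta)$ always exists, and Cardy's formula is an upper bound at every temperature. We show that $\ce$ is unchanged by taking an orbifold with respect to a reductive group, and we bound the number of irreducible modules by the asymptotic dimension. Our main result is that, for each $N$, the effective central charges of all such algebras that are strongly generated in weights at most $N$ form a closed well-ordered subset of $\R$ of order type $\omega^\omega$. Furthermore, the strongly rational algebras among them with a given value of $\ce$ have only finitely many characters, central charges and modular tensor categories.
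\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Orbifolding is one of the main ways of producing new two-dimensional conformal field theories (CFTs) from old ones. For a long time, the mathematical problem was to show that the procedure works. Tan \cite{Tan25,Tan26} proved the convergence of products of twisted intertwining operators in the mostly untwisted case and in the abelian case. Riesen \cite{Rie26} proved that $C_2$-cofiniteness passes to the fixed points of any finite group. With a theorem of McRae \cite{McR}, this shows that finite orbifolds of strongly rational vertex operator algebras are strongly rational. The $G$-crossed tensor category of twisted modules is constructed in \cite{Xu26a}.

One can now ask what the totality of the theories looks like. The first invariant to consider is the central charge $c$, or, in the absence of unitarity, the effective central charge $\ce$. Both are rational numbers for a strongly rational vertex operator algebra \cite{AM88,DLM00}. The unitary values below $1$ were found in \cite{FQS84}, and there are classification theorems when $c,\ce<1$ \cite{DZ08} and when $c=\ce=1$ \cite{GR26,Xu26b}. Beyond this range, H\"ohn \cite{Hoh03} pointed out how little is known about the set of values that occur.

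The known examples share a pattern. The effective central charges
\[
1-\frac{6}{pq},\qquad \frac{k\dim\mathfrak{g}}{k+h^\vee},\qquad \frac{2(k-1)}{k+2}
\]
of the minimal models, the affine models and the parafermions have accumulation points, but they approach them only from below. The limit is the effective central charge of the generic member of the family. Volumes of hyperbolic $3$-manifolds behave in the same way under Dehn filling. By the theorem of J{\o}rgensen and Thurston (see \cite{Gro81}), those volumes form a closed well-ordered set of order type $\omega^\omega$, and each volume belongs to finitely many manifolds. Fujiwara and Sela \cite{FS23} proved an analogue for the growth rates of a hyperbolic group.

In this paper, we prove such a theorem for vertex operator algebras. Let $\W_N$ be the class of simple self-dual vertex operator algebras of CFT type that are strongly generated in weights at most $N$. The number of generators and their operator product expansions are arbitrary. We prove the following statements in Theorems~\ref{thm:wo} and~\ref{thm:finite}.
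\begin{enumerate}
\item[(1)] \emph{The effective central charges of the algebras in $\W_N$ form a closed well-ordered subset of $\R$ of order type $\omega^\omega$.}
\item[(2)] \emph{The strongly rational algebras in $\W_N$ with a given effective central charge have only finitely many characters and lie in only finitely many genera.}
\end{enumerate}
Here a genus is a pair consisting of a modular tensor category and a central charge \cite{Hoh03}. Statement (1) assumes neither rationality nor unitarity. Although the algebras in $\W_N$ vary in continuous families, $\ce$ takes only countably many values, and there is a gap above every real number. In particular, there is no infinite strictly decreasing sequence of central charges of unitary rational CFTs whose generating fields have bounded weight.

Statement (2) is complementary to H\"ohn's conjecture that each genus is finite \cite{Hoh03,MR24}. That conjecture fixes the module category, whereas (2) bounds it.

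The main tool comes from permutation orbifolds. By \cite{BDM02}, the space $V$ is a twisted module for $V^{\otimes k}$ with respect to a $k$-cycle, and the twisted vertex operators are essentially products of $k$ vertex operators placed at the $k$-th roots of unity. Dong and Mason \cite{DM97} showed that the vertex operator map of a simple algebra is injective on $V\otimes V$. We prove a version for $k$ factors with a sharp bound on weights. It shows that Cardy's asymptotic formula \cite{Car86} is an upper bound at all temperatures, so $\ce$ cannot jump upward in a limit. It also gives the existence of the growth rate in the asymptotic data of Kac and Wakimoto \cite{KW88} for the vacuum module.

The opposite inequality comes from the Hilbert basis theorem. The use of ultraproducts for this purpose is modeled on the work of de Fernex and Musta\c{t}\u{a} \cite{dFM09} on log canonical thresholds. Limits of CFTs were studied from a geometric point of view in \cite{KS01,RW04}.

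We do not know whether (1) remains true for strongly rational algebras without a bound on the weights of the generators. We do show that the bound is needed only up to orbifolding. Statement (2) is false without the bound, as the lattice algebras of rank one show.

We first fix notation. In Section~\ref{sec:ineq}, we prove the inequality for permutation-twisted vertex operators and define $\ce$. In Section~\ref{sec:orb}, we show that $\ce$ is invariant under orbifolding. In Section~\ref{sec:mod}, we refine the inequality so that it detects the modules of $V$. In Section~\ref{sec:lim}, we construct limits of vertex operator algebras and prove (1). In Section~\ref{sec:rat}, we assume that the algebras are strongly rational and prove (2).

\section{Notation and conventions}

We work over $\C$ and use the definitions in \cite{LL04}. Throughout, $V$ is a simple self-dual vertex operator algebra of CFT type. Thus $V=\coprod_{n\geq0}V_{(n)}$, each $V_{(n)}$ is finite dimensional, $V_{(0)}=\C\one$, and $V$ has a non-degenerate invariant bilinear form with $(\one,\one)=1$. Conversely, an algebra of CFT type with such a form is simple, since a proper ideal is orthogonal to $\one$ and hence to $V$. We have $L(1)V_{(1)}=0$ \cite{Li94}, and therefore
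\begin{equation}\label{eq:qp}
V=\C\one\oplus\coprod_{h\geq1}\coprod_{i\geq0}L(-1)^iQ_h,\qquad Q_h=V_{(h)}\cap\ker L(1).
\end{equation}

For a space $U$ graded by weight, we write $U_{\leq n}=\coprod_{m\leq n}U_{(m)}$ and
\[
\chi_U(\beta)=\sum_{n\geq0}\dim U_{(n)}\,e^{-\beta n}\in[0,\infty],\qquad\beta>0.
\]
We call $\chi_V$ the \emph{character} of $V$. Tensor products are graded by total weight. For $k\in\Z_{>0}$ and $r\in\Z$, summing geometric series gives
\begin{equation}\label{eq:sum}
(1-e^{-k\beta})\sum_{w\geq0}\dim U_{\leq kw+r}\,e^{-k\beta w}\leq e^{\beta r}\chi_U(\beta),
\end{equation}
with equality when $k=1$ and $r=0$.

We write
\[
Y(a,z)=\sum_{n\in\Z}a_nz^{-n-1},\qquad X(a,z)=Y(z^{L(0)}a,z)=\sum_{n\in\Z}a(n)z^{-n},
\]
so that $a(n)$ lowers weights by $n$. A matrix element of a product of vertex operators is identified with the rational function to which it converges. For homogeneous $a$ and $b$, the pole of $Y(a,z_1)Y(b,z_2)$ at $z_1=z_2$ has order at most $\wt a+\wt b$. The coefficient of this order is the scalar $B(a,b)$ defined by
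\begin{equation}
a_{\wt a+\wt b-1}b=B(a,b)\one.
\end{equation}
We extend $B$ bilinearly to $V$ and multiplicatively to $V^{\otimes k}$.

We use $A(V)=V/O(V)$ for Zhu's algebra \cite{Zhu96}. The image of the conformal vector $\omega$ is central in $A(V)$. Every $A(V)$-module is the top level $M(0)$ of an admissible $V$-module $M=\coprod_{n\geq0}M(n)$, with $a$ acting as $a(0)$ \cite{DLM98}. We say that $V$ is \emph{strongly rational} if it is also rational and $C_2$-cofinite.

\section{An inequality for permutation-twisted vertex operators}\label{sec:ineq}

The form $B$ pairs vectors of different weights, so the following fact needs a proof.

\begin{lemma}\label{lem:B}
The restriction of $B$ to $(V^{\otimes k})_{(w)}$ is non-degenerate for all $k$ and $w$.
\end{lemma}

\begin{proof}
We have $(\one,Y(a,z_1)Y(b,z_2)\one)=B(a,b)(z_1-z_2)^{-\wt a-\wt b}$. Put $Q_0=\C\one$. The spaces $Q_h$ are mutually orthogonal for $B$, and $B(a,b)=(-1)^h(a,b)$ is non-degenerate on $Q_h$. For $a,b\in Q_h$ with $h\geq1$, differentiating gives
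\[
B(L(-1)^ia,L(-1)^jb)=(-1)^iB(a,b)\int_0^\infty y^{i+j}\,\frac{y^{2h-1}e^{-y}}{\Gamma(2h)}\,dy .
\]
By \eqref{eq:qp}, the space $(V^{\otimes k})_{(w)}$ is an orthogonal sum of spaces $Q_{h_1}\otimes\cdots\otimes Q_{h_k}\otimes P$. Here $P$ is the space of homogeneous polynomials of degree $w-\sum_l h_l$, with one variable for each non-zero $h_l$. After changing the signs of some rows, the matrix of $B$ on this summand is the tensor product of the non-degenerate forms on the $Q_{h_l}$ with a Gram matrix of distinct monomials in an $L^2$-space. The last matrix is positive definite.
\end{proof}

Fix $k\in\Z_{>0}$ and let $\zeta=e^{2\pi\iu/k}$. For $\xi=a^1\otimes\cdots\otimes a^k$, define
\begin{equation}
X(\xi,z)=X(a^1,\zeta z)X(a^2,\zeta^2z)\cdots X(a^k,\zeta^kz),
\end{equation}
and extend linearly to $V^{\otimes k}$. Up to a change of local coordinates, this is the twisted vertex operator of \cite{BDM02} at the point $z^k$. We will only use the rationality of its matrix elements.

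\begin{lemma}\label{lem:inj}
For each $w\geq0$, the linear map
\[
(V^{\otimes k})_{\leq w}\to(V_{\leq kw})^*\oplus(V_{\leq kw})^*,\qquad
\xi\mapsto\Big((\,\cdot\,,X(\xi,1)\one),\ (\one,X(\xi,1)\,\cdot\,)\Big)
\]
is injective.
\end{lemma}

\begin{proof}
Suppose that $\xi\neq0$ is in the kernel. Let $\xi_0$ be its non-zero component of largest weight, say $w_0$. By Lemma~\ref{lem:B}, there is $\xi'\in(V^{\otimes k})_{(w_0)}$ with $B(\xi',\xi_0)\neq0$. Consider the rational function
\[
f(z)=(\one,X(\xi',z)X(\xi,1)\one).
\]
Its poles in $\C^\times$ lie at the $k$-th roots of unity. At such a point, each of the $k$ fields of $\xi'$ meets exactly one field of $\xi$. Hence each pole has order at most $2w_0$. The coefficient of $(z-1)^{-2w_0}$ is $B(\xi',\xi_0)$, so $f\neq0$.

Let $P_m$ be the projection onto $V_{(m)}$. The expansions of $f$ for $|z|>1$ and for $0<|z|<1$ are
\[
\sum_{m\geq0}z^{-m}(\one,X(\xi',1)P_mX(\xi,1)\one)\quad\text{and}\quad\sum_{m\geq0}z^{m}(\one,X(\xi,1)P_mX(\xi',1)\one),
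\]
respectively. Since $\xi$ is in the kernel, the terms with $m\leq kw$ vanish in both series. Thus $f$ has at least $2kw+2$ zeros and at most $2kw$ poles on the Riemann sphere, which is impossible.
\end{proof}

\begin{theorem}\label{thm:cardy}
For all $\beta>0$ and $k\in\Z_{>0}$, we have
\begin{equation}\label{eq:super}
\chi_V(k\beta)^k\leq\chi_V(\beta).
\end{equation}
The limit
\begin{equation}\label{eq:ceff}
\ce(V)=\frac{6}{\pi^2}\lim_{\beta\to0}\beta\log\chi_V(\beta)
\end{equation}
exists in $[0,\infty]$. If it is finite, then for all $\beta>0$ and $n\geq0$,
\begin{equation}\label{eq:cardy}
\chi_V(\beta)\leq\exp\left(\frac{\pi^2\ce(V)}{6\beta}\right)\qquad\text{and}\qquad\dim V_{\leq n}\leq\exp\left(2\pi\sqrt{\frac{\ce(V)\,n}{6}}\right).
\end{equation}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:inj} gives $\dim(V^{\otimes k})_{\leq w}\leq2\dim V_{\leq kw}$. We multiply by $(1-e^{-k\beta})e^{-k\beta w}$, sum over $w$ and use \eqref{eq:sum} to obtain $\chi_V(k\beta)^k\leq2\chi_V(\beta)$. Applying this to $V^{\otimes m}$, taking $m$-th roots and letting $m\to\infty$ gives \eqref{eq:super}.

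Fix $\beta_0>0$. For $\beta\leq\beta_0$, let $k=\lfloor\beta_0/\beta\rfloor$. Since $\chi_V$ is non-increasing,
\[
\beta\log\chi_V(\beta)\geq k\beta\log\chi_V(k\beta)\geq k\beta\log\chi_V(\beta_0).
\]
As $\beta\to0$, we have $k\beta\to\beta_0$. Hence $\liminf_{\beta\to0}\beta\log\chi_V(\beta)\geq\beta_0\log\chi_V(\beta_0)$ for every $\beta_0$. So the limit exists and equals the supremum. This proves the first inequality in \eqref{eq:cardy}. The second follows from $\dim V_{\leq n}\leq e^{\beta n}\chi_V(\beta)$ by taking the infimum over $\beta$.
\end{proof}

\begin{definition}
We call $\ce(V)$ the \emph{effective central charge} of $V$. When it is finite, the \emph{asymptotic dimension} of $V$ is
\[
\delta(V)=\limsup_{\beta\to0}\chi_V(\beta)\exp\left(-\frac{\pi^2\ce(V)}{6\beta}\right)\in[0,1].
\]
\end{definition}

For strongly rational $V$, this is the usual effective central charge, as we recall in Lemma~\ref{lem:rat}.

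\begin{remark}
The first bound in \eqref{eq:cardy} is asymptotically attained by every strongly rational holomorphic vertex operator algebra, since modular invariance gives $\delta(V)=1$.
\end{remark}

\section{The effective central charge of an orbifold}\label{sec:orb}

In this section, $G$ is a group of automorphisms of $V$ that acts completely reducibly on each $V_{(n)}$. For example, $G$ can be finite, compact or reductive. The invariant form is preserved by $G$, so it is non-degenerate on the fixed-point subalgebra $V^G$. Hence $V^G$ is again simple, self-dual and of CFT type.

\begin{theorem}\label{thm:orb}
We have $\ce(V^G)=\ce(V)$.
\end{theorem}

\begin{proof}
Clearly $\ce(V^G)\leq\ce(V)$, so we may assume that $\ce(V^G)$ is finite. The map in Lemma~\ref{lem:inj} is $G$-equivariant. Taking invariants and summing as before gives
\begin{equation}\label{eq:inv}
\chi_{(V^{\otimes k})^G}(\beta)\leq2\chi_{V^G}(\beta/k)\leq2\exp\left(\frac{\pi^2k\,\ce(V^G)}{6\beta}\right).
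\end{equation}

Fix $n$, and let $U=V_{\leq n}$ and $k=2l$. The span of the image of $G$ in $\End(U^{\otimes l})$ lies in the $l$-th symmetric power of $\End U$. So its dimension is at most $b_l=(l+1)^{(\dim U)^2}$. Let $U_w=(U^{\otimes l})_{(w)}$, and suppose that its irreducible constituents have dimensions $d_i$ and multiplicities $m_i$. Then $\sum_id_i^2\leq b_l$. Since $U_w$ is a self-dual $G$-module, the Cauchy--Schwarz inequality gives
\[
\dim(U_w\otimes U_w)^G=\sum_im_i^2\geq(\dim U_w)^2/b_l.
\]
Using the same inequality for the sum over $w=0,\dots,nl$, we obtain
\[
\chi_{(V^{\otimes2l})^G}(\beta)\geq\frac{1}{b_l}\sum_w\left(\dim U_w\,e^{-\beta w}\right)^2\geq\frac{\chi_U(\beta)^{2l}}{(nl+1)b_l}.
\]
We compare this with \eqref{eq:inv}, take $2l$-th roots and let $l\to\infty$. The result is $\chi_U(\beta)\leq\exp(\pi^2\ce(V^G)/6\beta)$. Letting $n\to\infty$ gives $\ce(V)\leq\ce(V^G)$.
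\end{proof}

\section{Modules and the asymptotic dimension}\label{sec:mod}

We now return to the case $k=2$ of Lemma~\ref{lem:inj}, and show that its dimension inequality improves when $V$ has many modules.

Let $\mathfrak m_1,\dots,\mathfrak m_r$ be distinct maximal two-sided ideals of $A(V)$. Choose admissible modules $M_p$ with $M_p(0)=A(V)/\mathfrak m_p$. These top levels need not be finite dimensional. Choose $v_p\in M_p(0)$ and $v_p'\in M_p(0)^*$ with $\langle v_p',v_p\rangle=1$, and extend $v_p'$ by zero to $M_p$. By the Chinese remainder theorem, there are $s\in\Z_{\geq0}$ and $e^1,\dots,e^r\in V_{\leq s}$ such that $e^l(0)$ acts on $M_p(0)$ as the identity if $l=p$ and as zero otherwise.

Fix $w\geq0$ and let $W=(V\otimes V)_{\leq w}$. For $p=1,\dots,r$ and $j\geq0$, define a bilinear form on $W$ by
\begin{equation}
g^p_j(a\otimes b,a'\otimes b')=\sum_{\substack{m,n\geq0\\ m+n=j}}\langle v_p',\,a(m)a'(-m)\,b'(n)b(-n)\,v_p\rangle .
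\end{equation}
We will bound the ranks of these forms from below and from above.

\begin{lemma}\label{lem:lower}
For each $p$, we have $\sum_{j=0}^w\rank g_j^p\geq\frac12\dim W$.
\end{lemma}

\begin{proof}
For homogeneous $a,a'\in V$, let $R(a,a';z)=\sum_{m\geq0}a(m)a'(-m)z^m$, acting on $M_p(0)$. This is the component of $X(a,1)X(a',z)$ that maps $M_p(0)$ to itself. By locality, $(1-z)^{\wt a+\wt a'}R(a,a';z)$ is a polynomial whose value at $z=1$ is the scalar $B(a,a')$. Furthermore, $R(a,a';z^{-1})=R(a',a;z)$ as rational functions.

For $\xi=a\otimes b$ and $\xi'=a'\otimes b'$, we have
\[
g(\xi,\xi';z):=\sum_{j\geq0}g_j^p(\xi,\xi')z^j=\langle v_p',R(a,a';z)R(b',b;z)v_p\rangle .
\]
Hence, for all $\xi,\xi'\in W$, the function $g(\xi,\xi';z)$ is rational and satisfies $g(\xi,\xi';z^{-1})=g(\xi',\xi;z)$. Its only pole is at $z=1$ and has order at most $2w$.

If $\xi$ and $\xi'$ have weights at most $w_0$, then the coefficient of $(1-z)^{-2w_0}$ is obtained by pairing their components of weight $w_0$ by the form $B(a,a')B(b',b)$. Since $B(b',b)=(-1)^{\wt b+\wt b'}B(b,b')$, this form is non-degenerate on $W_{(w_0)}$ by Lemma~\ref{lem:B}.

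Let $K\subseteq W$ be the intersection of the left kernels of $g_0^p,\dots,g_w^p$. For $\xi,\xi'\in K$, the function $g(\xi,\xi';z)$ vanishes to order at least $w+1$ at both $0$ and $\infty$, so it is zero. Therefore the projection of $K\cap W_{\leq w_0}$ to $W_{(w_0)}$ is isotropic, and has dimension at most $\frac12\dim W_{(w_0)}$. Summing over $w_0$ gives $\dim K\leq\frac12\dim W$, which implies the result.
\end{proof}

\begin{lemma}\label{lem:upper}
For every $t\in\Z_{\geq0}$, we have
\[
\sum_{p=1}^r\sum_{j=0}^w\rank g_j^p\leq\dim V_{\leq2w+t+s}+r\dim V_{\leq2w-t}.
\]
\end{lemma}

\begin{proof}
Choose a complement $S_j^p\subseteq W$ to the left kernel of $g_j^p$. If $\mathcal O$ is a product of vertex operators, define
\[
\Lambda_j^p(a\otimes b;\mathcal O)=\sum_{\substack{m,n\geq0\\ m+n=j}}\langle v_p',\,a(m)\,\mathcal O\,b(-n)\,v_p\rangle .
\]
For $\xi=(\xi_j^p)\in\bigoplus_{p=1}^r\bigoplus_{j=0}^wS_j^p$, put $\Lambda(\mathcal O)=\sum_{p,j}\Lambda_j^p(\xi_j^p;\mathcal O)$. It suffices to show that the linear conditions
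\begin{align}
\Lambda(Y(v,1))&=0\quad\text{for all }v\in V_{\leq2w+t+s},\label{eq:plus}\\
\Lambda(Y(e^l,1)Y(v,-1))&=0\quad\text{for all }v\in V_{\leq2w-t}\text{ and }l=1,\dots,r\label{eq:minus}
\end{align}
force $\xi=0$.

Suppose that $\xi\neq0$ satisfies them. Let $j_0$ be the largest index such that $\xi_{j_0}^l\neq0$ for some $l$, and fix such an $l$. Choose homogeneous $a',b'$ with $\wt a'+\wt b'\leq w$ and $g_{j_0}^l(\xi_{j_0}^l,a'\otimes b')\neq0$. Consider the rational function
\[
f(z)=\Lambda\big(X(a',z^{-1})\,Y(e^l,1)\,X(b',z)\big).
\]
Its poles lie in $\{0,\infty,1,-1\}$. We bound its order of vanishing at each of these points from below.

\textbf{The points $0$ and $\infty$.} Near $z=0$, a term of $\Lambda_j^p$ has the form
\[
\langle v_p',\,a(m)\,a'(-m')\,Y(e^l,1)\,b'(n')\,b(-n)\,v_p\rangle\,z^{-m'-n'}.
\]
It vanishes unless $m'\leq m$ and $n'\leq n$. If both equalities hold, then only the action of $e^l(0)$ on $M_p(0)$ contributes. So $f$ has order at least $-j_0\geq-w$ at $0$, and the coefficient of $z^{-j_0}$ is $g_{j_0}^l(\xi_{j_0}^l,a'\otimes b')$. In particular, $f\neq0$. Expanding with the three operators in the reverse order shows that $f$ has order at least $-w$ at $\infty$.

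\textbf{The point $1$.} Put $u_1=z^{-1}-1$ and $u_2=z-1$. By associativity, up to a power of $z$, the expansion of $f$ at $z=1$ is
\[
\sum_{n\geq0}\Lambda\big(Y(P_nY(a',u_1)Y(b',u_2)e^l,1)\big).
\]
The $n$-th term is a sum of homogeneous rational functions of $(u_1,u_2)$ of degrees at least $n-w-s$, with poles only on $u_1u_2(u_1-u_2)=0$. Since $u_1/u_2\to-1$ as $z\to1$, this term has order at least $n-w-s$ at $z=1$. By \eqref{eq:plus}, only the terms with $n>2w+t+s$ occur. So $f$ has order at least $w+t+1$ at $1$.

\textbf{The point $-1$.} Put $u_1=z^{-1}+1$ and $u_2=z+1$. Again $u_1/u_2\to-1$. Up to a power of $z$, the expansion of $f$ is now
\[
\sum_{n\geq0}\Lambda\big(Y(e^l,1)\,Y(P_nY(a',u_1)Y(b',u_2)\one,-1)\big),
\]
and the $n$-th term has order at least $n-w$. By \eqref{eq:minus}, $f$ has order at least $w-t+1$ at $-1$.

The four orders add up to at least $2$. This is impossible for a non-zero rational function with no other poles.
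\end{proof}

\begin{theorem}\label{thm:delta}
Assume that $\ce(V)<\infty$ and $\delta(V)>0$. Then $A(V)$ has at most $\delta(V)^{-4}$ maximal two-sided ideals, and the image of $\omega$ in $A(V)$ is algebraic over $\C$. In particular, $V$ has at most $\delta(V)^{-4}$ irreducible ordinary modules.
\end{theorem}

\begin{proof}
Suppose that there are $r$ distinct maximal ideals. By Lemmas~\ref{lem:lower} and~\ref{lem:upper},
\[
\frac r2\dim(V\otimes V)_{\leq w}\leq\dim V_{\leq2w+t+s}+r\dim V_{\leq2w-t}
\]
for all $w,t\geq0$, where $s$ depends on neither $w$ nor $t$. Summing over $w$ with \eqref{eq:sum} gives
\[
\chi_V(2\beta)^2\leq2\left(r^{-1}e^{\beta(t+s)}+e^{-\beta t}\right)\chi_V(\beta).
\]
We take $t=\lfloor(\log r)/2\beta\rfloor$, bound $\chi_V(\beta)$ by \eqref{eq:cardy} and let $\beta\to0$. This gives $\delta(V)^2\leq4r^{-1/2}$, that is, $r\leq16\,\delta(V)^{-4}$. The algebra $A(V^{\otimes m})=A(V)^{\otimes m}$ has at least $r^m$ maximal ideals, and $\delta(V^{\otimes m})=\delta(V)^m$. Hence $r^m\leq16\,\delta(V)^{-4m}$ for all $m$, and $r\leq\delta(V)^{-4}$.

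A maximal ideal contains $\omega-h$ for at most one $h\in\C$. Since $\omega$ is central, $\omega-h$ is therefore invertible for all but finitely many $h$. The dimension of $A(V)$ is countable, so these inverses are linearly dependent. Clearing denominators gives a non-zero polynomial that annihilates $\omega$.

Finally, inequivalent irreducible ordinary modules have inequivalent finite-dimensional simple top levels, whose annihilators are distinct maximal ideals.
\end{proof}

\begin{remark}
Arakawa and Kawasetsu \cite{AK18} proved that a quasi-lisse algebra has finitely many irreducible ordinary modules. The hypothesis of Theorem~\ref{thm:delta} involves only the numbers $\dim V_{(n)}$. For example, if $V$ has the same character as the Moonshine Module, then $\delta(V)=1$, so $V$ is its own unique irreducible ordinary module.
\end{remark}

\section{Limits of vertex operator algebras}\label{sec:lim}

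\begin{definition}
Let $N\in\Z_{>0}$. We write $V\in\W_N$ if $V$ is spanned by the \emph{monomials}
\begin{equation}\label{eq:mon}
a^{i_1}_{-n_1}\cdots a^{i_k}_{-n_k}\one,\qquad k\geq0,\quad n_1,\dots,n_k\geq1,
\end{equation}
where $a^1,\dots,a^r$ is a homogeneous basis of $V_{(1)}\oplus\cdots\oplus V_{(N)}$. We define
\[
\E_N=\{\ce(V):V\in\W_N\}.
\]
\end{definition}

The ordered monomials already span $V$. So $\chi_V(\beta)\leq\prod_{n\geq1}(1-e^{-\beta n})^{-r}$ and $\ce(V)\leq r$. Thus $\E_N\subseteq[0,\infty)$.

Let $V\in\W_N$ and $h_i=\wt a^i$. We call $(h_1,\dots,h_r)$ the \emph{type} of $V$. For $0\leq n<h_i+h_j$, write $a^i_na^j$ as a linear combination of the monomials of weight $h_i+h_j-n-1$. We call the list $t\in\C^d$ of all the coefficients a \emph{parameter} of $V$. It need not be unique. The number $d$ depends only on the type.

By a \emph{word} we mean a formal product of symbols $a^i_n$, where $a^i_n$ has weight $h_i-n-1$. Words act on every algebra of the given type.

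\begin{lemma}\label{lem:poly}
Fix a type. For each $n\geq0$, there are two matrices with entries in $\Q[T_1,\dots,T_d]$, possibly of infinite size, with the following property. If $V\in\W_N$ has this type and has parameter $t$, then their ranks at $T=t$ are $\dim V_{(n)}$ and $\dim C_2(V)_{(n)}$, respectively.
\end{lemma}

\begin{proof}
We first claim that, for each word $x$, the number $(\one,x\one)$ is the value at $t$ of a polynomial with rational coefficients that depends only on $x$. We use induction on the \emph{degree} of $x$, which is the sum of the numbers $h_i$ over its letters. The empty word is clear.

Let $a^i_n$ be the first letter of $x$. If $n<0$, then this letter raises weights, so $(\one,x\one)=0$. If $n\geq0$, then it annihilates $\one$. We move it to the right using
\[
[a^i_n,a^j_m]=\sum_{l\geq0}\binom nl(a^i_la^j)_{n+m-l}.
\]
The vector $a^i_la^j$ is a combination of monomials whose coefficients are entries of $t$. The degree of each of these monomials is at most its weight, which is less than $h_i+h_j$. By the iterate formula, a mode of a monomial acts on vectors of a given weight as a finite rational combination of words of the same degree as the monomial. Since there are no negative weights, this combination can be chosen independently of $V$. So all the resulting words have smaller degree than $x$, and the claim follows.

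Since $V$ is simple, a vector $v\in V_{(n)}$ is zero if and only if $(\one,xv)=0$ for all words $x$ of weight $-n$. We take the matrices with entries $(\one,xv)$. For the first matrix, $v$ runs over the monomials of weight $n$. For the second, $v$ runs over the vectors $u_{-2}u'$ of weight $n$ with $u$ and $u'$ monomials, expanded into words by the iterate formula.
\end{proof}

We now construct limits. Fix a non-principal ultrafilter on $\Z_{>0}$. We say that a statement holds for \emph{almost all} $i$ if the set of such $i$ is in the ultrafilter, and we use $\lim_i$ for the limit along the ultrafilter. The ultrapower $\mathbb K$ of $\C$ is an algebraically closed field of characteristic zero with the cardinality of the continuum. We fix a field isomorphism $\mathbb K\cong\C$.

Let $V^1,V^2,\ldots\in\W_N$, and assume that the numbers $\ce(V^i)$ are bounded. By \eqref{eq:cardy}, the numbers $\dim V^i_{(n)}$ are bounded for each $n$. Let $V^\infty_{(n)}$ be the ultraproduct of the spaces $V^i_{(n)}$. It is a $\mathbb K$-vector space of dimension $\lim_i\dim V^i_{(n)}$. Define
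\[
V^\infty=\coprod_{n\geq0}V^\infty_{(n)},
\]
with the modes, vacuum, conformal vector and bilinear form defined componentwise.

Each component of the Jacobi identity, applied to vectors of given weights, has a number of terms that is bounded independently of $i$. So $V^\infty$ is a vertex operator algebra of CFT type over $\mathbb K\cong\C$. Its form is invariant and non-degenerate. Almost all of the $V^i$ have the same type, and there are finitely many monomials of each weight. Hence $V^\infty\in\W_N$ has this type as well. If $t^i$ is a parameter of $V^i$, then the class $t^\infty\in\mathbb K^d$ of the sequence $(t^i)$ is a parameter of $V^\infty$.

\begin{proposition}\label{prop:limit}
We have $\ce(V^\infty)=\lim_i\ce(V^i)$. Furthermore, the following statements hold for almost all $i$.
\begin{enumerate}
\item[(i)] For all $n$, $\dim V^i_{(n)}\leq\dim V^\infty_{(n)}$ and $\dim C_2(V^i)_{(n)}\leq\dim C_2(V^\infty)_{(n)}$. In particular, $\ce(V^i)\leq\ce(V^\infty)$.
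\item[(ii)] Either $\chi_{V^i}=\chi_{V^\infty}$, or $\Q(t^i)$ has smaller transcendence degree over $\Q$ than $\Q(t^\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $i\leq\infty$, let $\mathfrak p_i$ be the prime ideal of polynomials in $\Q[T_1,\dots,T_d]$ that vanish at $t^i$. Each element of $\mathfrak p_\infty$ lies in $\mathfrak p_i$ for almost all $i$. Since $\mathfrak p_\infty$ is finitely generated, $\mathfrak p_\infty\subseteq\mathfrak p_i$ for almost all $i$.

Fix such an $i$. Every minor of a matrix in Lemma~\ref{lem:poly} that vanishes at $t^\infty$ also vanishes at $t^i$. This proves (i) for all $n$ at once. If $\mathfrak p_i=\mathfrak p_\infty$, then the ranks are equal. Otherwise, the inclusion of prime ideals is strict, so the transcendence degree drops. This proves (ii).

By (i), $\lim_i\ce(V^i)\leq\ce(V^\infty)$. On the other hand, \eqref{eq:cardy} gives
\[
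\sum_{n=0}^m\dim V^\infty_{(n)}e^{-\beta n}=\lim_i\sum_{n=0}^m\dim V^i_{(n)}e^{-\beta n}\leq\exp\left(\frac{\pi^2\lim_i\ce(V^i)}{6\beta}\right)
\]
for all $m$ and $\beta$. Letting $m\to\infty$ and then $\beta\to0$ gives $\ce(V^\infty)\leq\lim_i\ce(V^i)$.
\end{proof}

In the next theorem and its proof, $\omega$ denotes the first infinite ordinal.

\begin{theorem}[The well-ordering of effective central charges]\label{thm:wo}
For each $N\in\Z_{>0}$, the set $\E_N$ is a closed well-ordered subset of $\R$. Its order type is $\omega^\omega$.
\end{theorem}

\begin{proof}
Suppose that $V^i\in\W_N$ and that $\ce(V^i)$ converges to $\gamma\in\R$. By Proposition~\ref{prop:limit}, $\gamma=\ce(V^\infty)\in\E_N$. So $\E_N$ is closed. Also, $\ce(V^i)\leq\gamma$ for almost all $i$, so the sequence is not strictly decreasing. Every strictly decreasing sequence in $\E_N$ would converge, so $\E_N$ is well-ordered.

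Fix $C>0$. Let $E_k$ be the set of numbers $\ce(V)\leq C$ such that $V\in\W_N$ has a parameter of transcendence degree at least $k$. Let $\gamma$ be an accumulation point of $E_k$. Choose algebras $V^i$ with such parameters so that $\ce(V^i)\to\gamma$ and $\ce(V^i)\neq\gamma$. Then $\chi_{V^i}\neq\chi_{V^\infty}$, so $\gamma\in E_{k+1}$ by Proposition~\ref{prop:limit}(ii). Hence the $k$-th derived set of $E_0=\E_N\cap[0,C]$ is contained in $E_k$.

By \eqref{eq:cardy}, only finitely many types occur with $\ce\leq C$. So $d$ is bounded, and $E_k$ is empty for large $k$. A compact well-ordered subset of $\R$ is homeomorphic to its ordinal, and an ordinal whose $k$-th derived set is empty is at most $\omega^k$. Since $C$ is arbitrary, the order type of $\E_N$ is at most $\omega^\omega$.

The class $\W_N$ is closed under tensor products, so $\E_N$ is closed under addition. It contains the numbers $3l/(l+2)$, $l\in\Z_{>0}$, which come from the simple affine algebras of $\mathfrak{sl}_2$. So $3k$ lies in the $k$-th derived set of $\E_N$, and the order type exceeds $\omega^k$ for every $k$.
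\end{proof}

Theorem~\ref{thm:orb} extends this to a class in which the generators have unbounded weights.

\begin{corollary}
Theorem~\ref{thm:wo} remains true if $\W_N$ is replaced by the class of algebras that can be joined to a member of $\W_N$ by finitely many steps of the form $V\leftrightarrow V^G$, with $V$ and $G$ as in Section~\ref{sec:orb}. \qed
\end{corollary}

\begin{remark}
For $N=1$, this larger class already contains all lattice vertex operator algebras and all of their finite orbifolds, because the Heisenberg algebra is the orbifold of a lattice algebra by a torus.
\end{remark}

\begin{remark}
One cannot replace $\ce$ by $c$ in Theorem~\ref{thm:wo}. The minimal models lie in $\W_2$, and their central charges $1-6(p-q)^2/pq$ are dense in $(-\infty,1)$.
\end{remark}

\section{Finiteness when $V$ is strongly rational}\label{sec:rat}

Let $V$ be strongly rational with central charge $c$. Let $M_0=V,M_1,\dots,M_m$ be its irreducible modules, let $h_j$ be the lowest weight of $M_j$, and let $h_{\min}=\min_jh_j$. Write $\ch_j(\tau)=\operatorname{tr}_{M_j}q^{L(0)-c/24}$, where $q=e^{2\pi\iu\tau}$. We will use the following known results.
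\begin{enumerate}
\item[(a)] The numbers $c$ and $h_j$ are rational. The functions $\ch_j$ are holomorphic on the upper half plane and transform under a representation $\rho$ of $\mathrm{SL}(2,\Z)$ \cite{Zhu96,DLM00}.
\item[(b)] Let $n$ be the order of $\rho(T)=\operatorname{diag}(e^{2\pi\iu(h_j-c/24)})$. Then $\Gamma(n)\subseteq\ker\rho$. The set of eigenvalues of $\rho(T)$ is stable under $\lambda\mapsto\lambda^{l^2}$ for all $l$ coprime to $n$ \cite{DLN15}.
\item[(c)] The $V$-modules form a modular tensor category \cite{Hua08}. Up to equivalence, there are finitely many modular tensor categories with a given number of simple objects \cite{BNRW16}.
\item[(d)] Each $M_j/C_2(M_j)$ is finite dimensional \cite{ABD04}. For Li's filtration, $\operatorname{gr}M_j$ is generated by $M_j/C_2(M_j)$ over the commutative algebra $\operatorname{gr}V$ \cite{Li05}. Also, $\dim A(V)\leq\dim V/C_2(V)$ \cite{DLM00}.
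\end{enumerate}
The \emph{genus} of $V$ is the pair consisting of $c$ and the equivalence class of its module category.

\begin{lemma}\label{lem:rat}
If $V$ is strongly rational, then $\ce(V)=c-24h_{\min}$ and $\delta(V)>0$.
\end{lemma}

\begin{proof}
By (a), the limits
\[
\alpha_j=\lim_{\beta\to0}\ch_j\left(\frac{\iu\beta}{2\pi}\right)\exp\left(-\frac{\pi^2(c-24h_{\min})}{6\beta}\right)=\sum_{k\,:\,h_k=h_{\min}}\rho(S)_{jk}\dim M_k(0)
\]
exist and are non-negative. They are not all zero, since $\rho(S)$ is invertible. By (d),
\[
\sum_{n\geq0}\dim M_j(n)e^{-\beta n}\leq\dim\big(M_j/C_2(M_j)\big)\,\chi_V(\beta).
\]
So each $\alpha_j$ is at most a multiple of $\alpha_0$. Hence $\alpha_0>0$, which proves both statements.
\end{proof}

The next proposition says that a non-trivial sequence of rational theories always degenerates to a theory with a continuum of conformal weights, and that it approaches this theory strictly from below.

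\begin{proposition}\label{prop:degenerate}
Let $V^1,V^2,\ldots\in\W_N$ be strongly rational, with $\ce(V^i)\leq C$ for all $i$. Assume that no two of them have both the same genus and the same character. Then $\omega$ is transcendental in $A(V^\infty)$, we have $\delta(V^\infty)=0$, and $\ce(V^i)<\ce(V^\infty)$ for almost all $i$.
\end{proposition}

\begin{proof}
Suppose that $\omega$ satisfies a monic polynomial of degree $D$ in $A(V^\infty)$. This is an identity among finitely many vectors of $V^\infty$. So $\omega$ satisfies a monic polynomial of degree $D$ in $A(V^i)$ for almost all $i$. For these $i$, the matrix $\rho(T)$ has at most $D$ distinct eigenvalues.

By (b), an eigenvalue of order $n$ produces as many eigenvalues as there are squares in $(\Z/n\Z)^\times$. This number tends to infinity with $n$. Hence the orders of the matrices $\rho(T)$ divide a fixed integer $n_1$.

Let $c_i$ be the central charge of $V^i$. By (a), (b) and Lemma~\ref{lem:rat}, the function $q^{-c_i/24}\sum_n\dim V^i_{(n)}q^n$ is invariant under $\Gamma(n_1)$, is holomorphic on the upper half plane, and is $O(q^{-C/24})$ at every cusp. The functions with these three properties form a finite-dimensional space. Its non-zero elements have only finitely many leading exponents, so $c_i$ is the same for almost all $i$. Its elements are determined by a fixed finite set of coefficients, and each $\dim V^i_{(n)}$ is the same for almost all $i$. Hence $\chi_{V^i}$ is the same for almost all $i$, and therefore equals $\chi_{V^\infty}$.

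Choose one such $i$ for which Proposition~\ref{prop:limit}(i) also holds. Since $V^i$ is $C_2$-cofinite, there is $n_0$ such that
\[
\dim C_2(V^\infty)_{(n)}\geq\dim C_2(V^i)_{(n)}=\dim V^i_{(n)}=\dim V^\infty_{(n)}\qquad\text{for all }n>n_0.
\]
We transfer finitely many of these equalities back to the sequence. For almost all $i$, we obtain $V^i_{(n)}\subseteq C_2(V^i)$ when $n_0<n\leq n_0+N$. The graded algebra $V^i/C_2(V^i)$ is generated in degrees at most $N$, so it vanishes in all degrees above $n_0$.

By (d), the number of irreducible $V^i$-modules is then at most $\dim V^\infty_{\leq n_0}$. By (c), almost all of the $V^i$ lie in one genus. They also have the same character, which contradicts our assumption. Thus $\omega$ is transcendental in $A(V^\infty)$.

By Theorem~\ref{thm:delta}, $\delta(V^\infty)=0$. For almost all $i$, we have $\chi_{V^i}\leq\chi_{V^\infty}$ by Proposition~\ref{prop:limit}(i). If $\ce(V^i)=\ce(V^\infty)$ for such an $i$, then $\delta(V^i)\leq\delta(V^\infty)=0$, which contradicts Lemma~\ref{lem:rat}.
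\end{proof}

\begin{theorem}\label{thm:finite}
Let $N\in\Z_{>0}$ and $\gamma\in\R$. The strongly rational algebras $V\in\W_N$ with $\ce(V)=\gamma$ have only finitely many characters and lie in only finitely many genera.
\end{theorem}

\begin{proof}
Otherwise, there is a sequence as in Proposition~\ref{prop:degenerate} with $\ce(V^i)=\gamma$ for all $i$. That proposition gives $\gamma<\ce(V^\infty)$, whereas Proposition~\ref{prop:limit} gives $\gamma=\ce(V^\infty)$.
\end{proof}

If no module has a negative conformal weight, then $\ce(V)=c$. This applies to all unitary strongly rational algebras, since their irreducible modules are unitarizable \cite{OAI26}. Theorems~\ref{thm:wo} and~\ref{thm:finite} then take the following form.

\begin{corollary}
Fix $N$, and consider the unitary strongly rational vertex operator algebras that are strongly generated in weights at most $N$. Their central charges form a well-ordered set with countable closure. For every $\gamma\in\R$, there is $\varepsilon>0$ such that none of them has central charge in $(\gamma,\gamma+\varepsilon)$. Those with central charge $\gamma$ realize only finitely many modular tensor categories. \qed
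\end{corollary}

\begin{remark}
Theorem~\ref{thm:finite} counts genera and characters, and we have not shown that there are finitely many isomorphism classes. That statement follows from the theorem together with the finiteness of each genus (Conjecture 3.5 of \cite{Hoh03}).
\end{remark}

\begin{remark}
Sections~\ref{sec:ineq}, \ref{sec:orb} and~\ref{sec:mod} make no assumption on generators. The inequality $\ce(V^\infty)\leq\lim_i\ce(V^i)$ does not need one either. In the proof of well-ordering, the bound $N$ is used only for the opposite inequality. So a strictly decreasing sequence of effective central charges, if one exists, must come from algebras that require generators of larger and larger weight, even after any finite number of orbifold steps.
\end{remark}

\end{document}
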